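\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Rank and finite covers of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a finite index subgroup of a compact $3$-manifold group has $n$ generators, then adjoining $O(\log n)$ elements to it gives the whole group. The constant is universal and the logarithm is optimal. Hence a rank $r$ drops by at most $O(\log r)$ in a finite cover. For hyperbolic manifolds without closed essential surfaces the drop is bounded by a universal constant. This establishes a conjecture of P.~Shalen up to these error terms.
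\end{abstract}

\maketitle

\section{Introduction}

The {\it rank} $\rk(G)$ of a group $G$ is the least size of a generating set, and the rank $\rk(M)$ of a connected manifold $M$ is that of its fundamental group. For a subgroup $H$ of $G$, the {\it relative rank} $\rk(G,H)$ is the least number of elements which generate $G$ together with $H$. Adjoining a new element at least halves a finite index, so
\begin{equation}\label{eq-index}
\rk(G)\le \rk(H)+\rk(G,H)\quad\text{and}\quad \rk(G,H)\le\log_2[G:H].
\end{equation}
Thus the rank of a $d$-fold cover of $M$ is at least $\rk(M)-\log_2d$.

A closed hyperbolic $3$-manifold can have a finite cover of smaller rank, as A.~Reid showed \cite{Rei}. Shalen \cite{Sha} conjectured that the next question has a positive answer.

\begin{question}\label{q-shalen}
Let $M$ be a compact orientable hyperbolic $3$-manifold. Does every finite cover of $M$ have rank at least $\rk(M)-1$?
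\end{question}

In \cite{Sha} this accompanies the conjecture that rank equals Heegaard genus, which fails for Seifert manifolds \cite{BZ} and for hyperbolic manifolds \cite{Li}. The answer to Question \ref{q-shalen} is positive when the rank is detected by homology modulo a prime, by work of Shalen and Wagreich \cite{SW}. The analogous problem for the Heegaard genus of double covers is studied in \cite{RR}, and \cite{BS} describes the manifolds of bounded rank whose injectivity radius is bounded below. We know of no published lower bound for the rank of a finite cover that depends only on $\rk(M)$ and tends to infinity with it.

Our main result gives such a bound for all $3$-manifolds. Throughout, $C$ denotes a universal constant, which may change from one statement to the next.

\begin{theorem}\label{thm-main}
Let $G$ be the fundamental group of a compact $3$-manifold, and let $H$ be a subgroup of finite index generated by $n$ elements. Then
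$$\rk(G,H)\le C\log(n+2).$$
\end{theorem}

We call an orientable hyperbolic $3$-manifold of finite volume {\it small} if every closed embedded incompressible surface in it is parallel to a cusp. A closed one is small exactly when it is non-Haken. For these manifolds we prove more.

\begin{theorem}\label{thm-small}
Let $G$ be the fundamental group of a small hyperbolic $3$-manifold of rank $r$, and let $H$ be a subgroup of finite index generated by $n$ elements. Then
$$\rk(G,H)\le C\log(2+n/r).$$
\end{theorem}

Applying \eqref{eq-index} in the only case of interest, $n<r$, we get the following.

\begin{corollary}\label{cor-cover}
Let $\tilde M$ be a finite cover of a $3$-manifold $M$ of rank $r$.
\begin{enumerate}
\item If $M$ is compact, then $\rk(\tilde M)\ge r-C\log(r+2)$.
\item If $M$ is a small hyperbolic manifold, then $\rk(\tilde M)\ge r-C$.
\end{enumerate}
\end{corollary}

So Shalen's conjecture holds asymptotically in general, and up to an additive constant for non-Haken manifolds. We do not reduce the error term to $1$, and the exact form of Question \ref{q-shalen} is not settled here.

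The logarithm in Theorem \ref{thm-main} cannot be improved. Take a hyperbolic surface bundle with closed fiber of genus $g$ whose monodromy acts trivially on homology modulo $2$, and put $k=2g+1$. Its group $G$ has rank $k$ and maps onto $(\Z/2\Z)^k$. The kernel $H$ has at most $k2^k$ generators, and $\rk(G,H)=k$. Moreover the theorem has no analogue for torsion-free hyperbolic groups. By the Rips construction \cite{Rip}, every finite group is a quotient of such a group by a $2$-generated subgroup.

The rank enters the study of links through the question of Cappell and Shaneson, which compares the bridge number of a link $L$ with its meridional rank $w(L)$. Boileau, Jang and Weidmann \cite{BJW} approach it through the {\it $\pi$-orbifold group} of $L$, the quotient of the link group by the squares of the meridians. This group contains the group of the $2$-fold branched cover $M_2(L)$ with index $2$. They also use that $w$ cannot increase under their degree-one maps, since these induce epimorphisms which preserve meridians. A map of higher degree need not be surjective on fundamental groups. Our results show that the rank is nevertheless almost monotone.

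\begin{proposition}\label{prop-degree}
\noindent a) Let $M\to N$ be a proper map of non-zero degree between compact connected orientable $3$-manifolds. Then $\rk(N)\le \rk(M)+C\log(\rk(M)+2)$. If the interior of $N$ is small hyperbolic, then $\rk(N)\le\rk(M)+C$.

\noindent b) If $M_2(L)$ admits a map of non-zero degree to a closed orientable $3$-manifold $N$, then $\rk(N)\le w(L)+C\log(w(L)+2)$.

\noindent c) Theorem \ref{thm-main} holds for the $\pi$-orbifold group of every link.
\end{proposition}

The essential case of Theorem \ref{thm-main} is the hyperbolic one, and its proof has two steps. First we find, in any cover of large degree and rank $n$, a set which covers the base about $n^2$ times and has boundary area $O(n)$. Then we show that such a set overlaps itself so much that adjoining one element to $H$ improves its isoperimetric ratio by a definite factor. This can happen only $O(\log n)$ times before the index becomes polynomial in $n$.

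The first step is a counterpart for the rank of the sweepout estimate that Lackenby \cite{Lac} used for the Heegaard genus. It relies on Kleiner's method \cite{Kle} for the total curvature of a convex hull. The second uses fiber products of graphs as in Stallings \cite{Sta}, and may be viewed as a quantitative relative of the covering theorem of Thurston and Canary \cite{Can}.

Section \ref{sec-graph} contains the second step and Section \ref{sec-area} the first. They are combined in Section \ref{sec-hyp}. We prove Theorem \ref{thm-small} in Section \ref{sec-small} and finish the proof of Theorem \ref{thm-main} in Section \ref{sec-final}. Proposition \ref{prop-degree} is deduced in Section \ref{sec-degree}.

\section{Coverings of graphs}\label{sec-graph}

Fix a finite connected graph $\Gamma$, a vertex $o$, and an epimorphism $\pi_1(\Gamma,o)\to G$. A finite index subgroup $H$ of $G$ determines a connected covering $\Gamma_H\to\Gamma$ whose fiber over $o$ is $H\backslash G$.

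Let $S$ be a multiset of $s\ge1$ vertices of $\Gamma$. For a function $f$ on the vertices of any finite covering of $\Gamma$, put
$$m(f)=\frac1s\sum_{v\in S}\ \sum_{x\text{ over }v}f(x),\qquad \ell(f)=\frac1s\sum_{\text{edges }xy}|f(x)-f(y)|.$$
We identify a set $A$ of vertices with its indicator function. Then $\ell(A)=|\delta A|/s$, where $\delta A$ is the set of edges with exactly one end in $A$.

Two properties will be used repeatedly. If $f$ takes non-negative integer values, then $m(f)$ and $\ell(f)$ are the sums of the corresponding quantities for the sets $\{f\ge i\}$, $i\ge1$. If $f$ is pushed forward under a covering map by summing over fibers, then $m(f)$ is unchanged and $\ell(f)$ does not increase.

We call $S$ {\it admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\ell(E)\ge\min\{m(E),1-m(E)\}$ for every set $E$ of vertices of $\Gamma$.
\item[(A2)] $\ell(A)\ge\min\{m(A),1/2\}$ for every finite index subgroup $H$ and every set $A$ of vertices of $\Gamma_H$ with $m(A)\le[G:H]/2$.
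\end{itemize}
The choice $S=\{o\}$ is admissible, because the graphs $\Gamma_H$ are connected. It suffices for Theorem \ref{thm-main}, and larger $S$ are needed only for Theorem \ref{thm-small}. Let $u$ be an integer valued function on the vertices of $\Gamma$, with median $u_0$ on $S$. Applying (A1) to its level sets gives
\begin{equation}\label{eq-poincare}
m(|u-u_0|)\le\ell(u).
\end{equation}

The goal of this section is the following proposition.

\begin{proposition}\label{prop-graph}
Let $S$ be admissible and $k\ge4$. Suppose that $\Gamma_H$ has a set of vertices $A$ with $k/4\le m(A)\le k$ and $\ell(A)\le\sqrt k/200$. Then $\rk(G,H)\le3000\log k$.
\end{proposition}

Fix $S$ and $k$, and put $\psi(x)=\min\{x,\sqrt x\}$. For a subgroup $H$ of finite index greater than $2k$, define
$$I(H)=\min\left\{\frac{\ell(A)}{\psi(m(A))}\ :\ A\text{ a set of vertices of }\Gamma_H,\ 0<m(A)\le k\right\}.$$
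By (A2) we have $I(H)\ge1/(2\sqrt k)$.

Let $1\le c\le k$, and let $f$ be a non-negative integer valued function on $\Gamma_H$ with $m(\supp f)\le c$. Since $\psi(x)\ge x/\sqrt c$ for $0\le x\le c$, summing over level sets gives
\begin{equation}\label{eq-sobolev}
\ell(f)\ge I(H)\,m(f)/\sqrt c.
\end{equation}

\begin{lemma}\label{lem-step}
Suppose that $[G:H]>2k$ and $I(H)\le1/100$. Then there is $g\in G$ such that $H'=\langle H,g\rangle$ satisfies either $[G:H']\le2k$ or $I(H')\le(1-2^{-11})^{1/2}I(H)$.
\end{lemma}

\begin{proof}
Let $A$ realize $I=I(H)$, and write $a=m(A)$ and $\lambda=\ell(A)$. If $a\le1$, then (A2) gives $I\ge1/2$. So $a>1$ and $\lambda=I\sqrt a\ge1/2$, whence
$$a\ge2500\quad\text{and}\quad\lambda\le a/5000.$$

Let $u$ be the push-forward of $A$ to $\Gamma$. Then $m(u)=a$ and $\ell(u)\le\lambda$, so $m(|u-a|)\le2\lambda$ by \eqref{eq-poincare}. Hence $|u-a|\le a/10$ on all but a fraction $1/250$ of $S$. The interval $[2a,4a]$ contains at least $a$ integers. For one of them, say $\tau$, the set $D=\{u\le\tau\}$ therefore satisfies $\ell(D)\le\lambda/a$.

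Consider the fiber product $\Gamma_H\times_\Gamma\Gamma_H$. Let $B$ be the set of its vertices $(x,y)$ which lie over $D$ and have $x,y\in A$ and $x\ne y$. The estimate on $u$ gives
$$m(B)\ge3a^2/4.$$
An edge of $\delta B$ either lies over an edge of $\delta D$ or has one of its two coordinates in $\delta A$. Thus
$$\ell(B)\le\tau^2\ell(D)+2\tau\lambda\le24a\lambda.$$

Let $Y_1,Y_2,\dots$ be the components of the fiber product. Let $f_j$ be the push-forward of $B\cap Y_j$ to the first factor, so that $\supp f_j\subset A$. Let $c$ be the largest of $1$ and the numbers $m(\supp f_j)$. By \eqref{eq-sobolev},
$$24aI\sqrt a\ \ge\ \sum_j\ell(f_j)\ \ge\ \frac I{\sqrt c}\sum_jm(f_j)\ \ge\ \frac{3a^2I}{4\sqrt c}.$$
Therefore $c\ge a/1024>1$, and we can fix $j$ with $m(\supp f_j)=c$.

Choose a vertex $(Hg_1,Hg_2)$ of $Y_j$ over $o$, and put $g=g_1g_2^{-1}$. The two maps $Y_j\to\Gamma_H\to\Gamma_{H'}$ agree at this vertex, so they agree everywhere. Hence every vertex of $\supp f_j$ has the same image in $\Gamma_{H'}$ as some other vertex of $A$.

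It follows that the push-forward $f$ of $A$ to $\Gamma_{H'}$ satisfies
$$m(f)=a,\qquad\ell(f)\le\lambda,\qquad m(\supp f)\le a-c/2\le(1-2^{-11})a.$$
If $[G:H']>2k$, then \eqref{eq-sobolev} for $H'$ gives $I(H')\le(1-2^{-11})^{1/2}\lambda/\sqrt a$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-graph}]
If $[G:H]>2k$, the hypothesis gives $I(H)\le1/100$. Apply Lemma \ref{lem-step} repeatedly. If the index still exceeds $2k$ after $t$ steps, then $1/(2\sqrt k)\le e^{-t/4096}/100$, so $t<2048\log k$. Once the index is at most $2k$, a further $\log_2(2k)$ elements suffice by \eqref{eq-index}.
\end{proof}

\section{Sets of small perimeter}\label{sec-area}

In this section $N$ is a closed orientable hyperbolic $3$-manifold whose group is generated by $n$ elements. We write $\Per$ for the perimeter. We use the standard compactness and regularity theory for sets of finite perimeter, see \cite{Mag,FM}.

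\begin{proposition}\label{prop-area}
Let $\mu$ be a measure on $N$ with bounded density, and let $0<a<b<\mu(N)$. Then there is a set $E\subset N$ with $a\le\mu(E)\le b$ and $\Per(E)\le4\pi n+10$.
\end{proposition}

Take a finite presentation of $\pi_1(N)$ on the $n$ generators, and cut its relators into triangles. This gives complexes $X_0\subset X_1\subset\dots\subset X_q$, each with a single vertex, such that:
\begin{itemize}
\item $X_0$ is a wedge of $n$ circles;
\item $X_{j+1}$ is obtained from $X_j$ by adding one triangle and at most one of its sides;
\item each map $\pi_1(X_0)\to\pi_1(X_j)$ is onto, and $\pi_1(X_q)=\pi_1(N)$.
\end{itemize}
Let $\phi:X_q\to N$ induce this identification and send edges to geodesics and triangles to geodesic triangles. Degenerate triangles are allowed.

\begin{lemma}\label{lem-hull}
Let $U\subset N$ be a compact connected domain whose boundary is smooth, non-empty and strictly mean convex. Suppose that $\phi(X_j)$ lies in the interior of $U$. Then $U$ is aspherical, and $\phi(X_j)$ has an open neighborhood in $U$ of perimeter at most $4\pi n+1$.
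\end{lemma}

\begin{proof}
We first change the metric near $\partial U$. Let $\sigma$ be the hyperbolic metric and $d$ the distance to $\partial U$. For small $\eta>0$, choose a smooth non-increasing function $\beta$ with $\beta=1$ near $0$ and $\beta=0$ on $[\eta,\infty)$. Put
$$f=\int_d^\infty\frac{\beta(t)}t\,dt.$$
Let $\kappa_1,\kappa_2$ be the principal curvatures of the level sets of $d$. The eigenvalues of the Hessian of $f$ are $\kappa_1\beta(d)/d$, $\kappa_2\beta(d)/d$, and a third which is at least $\beta(d)/d^2$. For small $\eta$ the $\kappa_i$ are bounded and have positive sum on $\{d\le\eta\}$. So the Hessian has non-negative trace on every plane.

The sectional curvature of $\sigma'=e^{2f}\sigma$ on a plane $\Pi$ is therefore
\begin{equation}\label{eq-curv}
K'(\Pi)=e^{-2f}\left(-1-\operatorname{tr}_\Pi\operatorname{Hess}f-|\nabla f|^2+|\nabla_\Pi f|^2\right)\le-e^{-2f}.
\end{equation}
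Near $\partial U$ the metric $\sigma'$ is a constant multiple of $\sigma/d^2$. Hence it is complete on the interior of $U$, its curvature is pinched between negative constants, and the compact set $\{d\ge t\}$ is convex for small $t$. In particular $U$ is aspherical and irreducible, and $\pi_1(U)$ is word hyperbolic. We take $\eta$ so small that $\sigma'=\sigma$ near $\phi(X_j)$.

Let $\Lambda$ be the image of $\pi_1(X_j)$ in $\pi_1(U)$. It is generated by $n$ elements. In the universal cover of $(\operatorname{int}U,\sigma')$, let $\mathcal C$ be the closed convex hull of the $\Lambda$-orbit of the base point. The lifted edges and triangles of $X_j$ are swept out by geodesic segments, so they lie in $\mathcal C$.

The quotient $Z=\mathcal C/\Lambda$ is compact. Indeed, by Thurston's hyperbolization theorem, $\pi_1(U)$ is a convex cocompact Kleinian group of infinite covolume. Its finitely generated subgroups are therefore quasiconvex \cite[Proposition 7.1]{Mor}. In pinched negative curvature, the convex hull of a quasiconvex set lies within bounded distance of that set \cite{Bow}.

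Let $Z_\delta$ be the closed $\delta$-neighborhood of $Z$ in the cover of $\operatorname{int}U$ associated with $\Lambda$. It is a compact convex $3$-manifold with $C^{1,1}$ boundary and fundamental group $\Lambda$. Thus
$$\chi(\partial Z_\delta)=2\chi(Z_\delta)\ge2-2n.$$
Let $0\le k_1\le k_2$ be the principal curvatures of $\partial Z_\delta$, which are defined almost everywhere. The Gauss equation, the Gauss--Bonnet theorem and \eqref{eq-curv} give
\begin{equation}\label{eq-gb}
\operatorname{area}_\sigma(\partial Z_\delta)\le4\pi(n-1)+\int_{\partial Z_\delta}k_1k_2\,dA_{\sigma'}.
\end{equation}

We estimate the integral by the method of \cite{Kle}. The points of $\partial Z_\delta$ whose nearest point in $Z$ is the base point lie on a sphere of radius $\delta$. They contribute at most $4\pi+o(1)$ as $\delta\to0$.

Let $p$ be any other point at which $\partial Z_\delta$ is twice differentiable, and let $x$ be its nearest point in $Z$. We claim that $k_1(p)\le c\delta$ for small $\delta$, where $c$ depends only on $\sigma'$. Take a small piece of surface $\Sigma$ through $x$, orthogonal to $[x,p]$ and curving away from $p$, with both principal curvatures at $x$ equal to $\delta$. By the Riccati equation, the parallel surface through $p$ has principal curvatures at most $c\delta$ at $p$.

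Suppose that $k_1(p)>c\delta$. Then near $p$ the set $Z_\delta\setminus\{p\}$ lies strictly on the inner side of this parallel surface. Consequently, near $x$, the set $Z\setminus\{x\}$ lies strictly on the inner side of $\Sigma$. So there is a strictly convex function $\theta$ defined near $x$ whose restriction to $Z$ has a strict maximum at $x$.

Remove from $\mathcal C$ all lifts of the small cap on which $\theta>\theta(x)-\epsilon$, where $\epsilon>0$ is small. A geodesic of $\mathcal C$ with both ends outside the caps cannot enter one, since $\theta$ would have an interior maximum along it. What remains is thus a smaller closed convex set containing the orbit of the base point. This contradiction proves the claim.

Let $\alpha(\delta)$ be the $\sigma'$-area of $\partial Z_\delta$. The points covered by the claim contribute at most
$$c\delta\int(k_1+k_2)\,dA_{\sigma'}=c\delta\,\alpha'(\delta)$$
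to the integral in \eqref{eq-gb}. The function $\alpha$ is non-negative and non-decreasing, so $\liminf_{\delta\to0}\delta\,\alpha'(\delta)=0$. Hence $\operatorname{area}_\sigma(\partial Z_\delta)\le4\pi n+1$ for some small $\delta$.

The image in $U$ of the interior of $Z_\delta$ is open and contains $\phi(X_j)$. Its boundary lies in the image of $\partial Z_\delta$, so it is the required neighborhood.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-area}]
Put $P=4\pi n+10$, and assume that the proposition fails. Then
\begin{equation}\label{eq-gap}
\Per(E)\le P\ \text{ and }\ \mu(E)\le b\quad\text{imply}\quad\mu(E)<a.
\end{equation}
We show by induction on $j$ that $\phi(X_j)$ lies in an open set $O$ with $\mu(O)<a$ and $\Per(O)\le P-1$. For $j=0$ a thin neighborhood of the geodesic loops will do.

Suppose that $O$ is given for $X_j$. Choose $0<\rho\le1$ such that the closed balls of radius $\rho$ centered on $\phi(X_j)$ are embedded, lie in $O$, and have $\mu$-measure less than $b-a$. Choose a smooth function $h>0$ on $N$ with $h>4/\rho$ on these balls and $\int_{N\setminus O}h\le1$.

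Let $E$ minimize $\Per(E)-\int_Eh$ among all sets with $\mu(E)\le b$. Comparison with $O$ gives
$$\Per(E)\le\Per(O)+\int_{E\setminus O}h\le P.$$
So $\mu(E)<a$ by \eqref{eq-gap}. The constraint is therefore inactive for small modifications of $E$. It follows that $E$ is a smooth domain whose boundary has mean curvature $h>0$.

Let $B$ be one of the chosen balls, with radial coordinate $t$. The vector field $(t/\rho)\partial_t$ has length at most $1$ and divergence at most $4/\rho$ on $B$. The divergence theorem gives
$$\Per(E\cup B)-\Per(E)\le\Per(B)-\Per(E\cap B)\le\frac4\rho\operatorname{vol}(B\setminus E).$$
Since $h>4/\rho$ on $B$, minimality forces $B\setminus E$ to have volume zero. Thus $\phi(X_j)$ lies in the interior of a component $U$ of $E$. As $\mu(U)<a$, we have $U\ne N$.

Lemma \ref{lem-hull} now gives an open set $O'$ with $\phi(X_j)\subset O'\subset U$ and $\Per(O')\le4\pi n+1$. Suppose that $j<q$, and add to $O'$ a thin neighborhood of the next triangle. A geodesic triangle has area less than $\pi$. So the union has perimeter at most $4\pi n+2\pi+2<P-1$ and measure less than $b$. By \eqref{eq-gap} its measure is less than $a$, which completes the induction.

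For $j=q$ we obtain an aspherical domain $U\ne N$ containing $\phi(X_q)$. The map $\pi_1(U)\to\pi_1(N)$ then has a section, which is induced by a map $N\to U$. Its composition with the inclusion is homotopic to the identity of $N$ but is not surjective. This is impossible.
\end{proof}

\section{Proof of Theorem \ref{thm-main} for hyperbolic manifolds}\label{sec-hyp}

Let $M$ be an orientable hyperbolic $3$-manifold of finite volume and $G=\pi_1(M)$. Fix a universal $\varepsilon>0$ such that the points of injectivity radius less than $2\varepsilon$ form a disjoint union of Margulis tubes and cusps. The {\it thin components} of $M$ are the components of the set where the injectivity radius is less than $\varepsilon$. Their complement, the thick part, is connected, and its group maps onto $G$.

Choose a maximal $\varepsilon/4$-separated subset of the thick part. The open balls $B_v=B(v,\varepsilon/4)$ about its points cover the thick part. Let $\Gamma$ be the graph on these points in which $v$ and $v'$ are joined by the shortest geodesic whenever $B_v$ meets $B_{v'}$. Then $\Gamma$ is finite and connected, and $\pi_1(\Gamma)\to G$ is onto. The valence of $\Gamma$ is at most a universal constant $\Delta\ge1$.

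\begin{proposition}\label{prop-hyp}
Let $S$ be an admissible multiset of $s$ vertices of $\Gamma$, each of multiplicity at most $\Delta$. If $H$ has finite index in $G$ and is generated by $n$ elements, then $\rk(G,H)\le C\log(2+n/s)$.
\end{proposition}

\begin{proof}
Let $\tilde M$ be the cover associated with $H$. The vertices of $\Gamma_H$ are points of $\tilde M$, and the $\varepsilon$-balls about them are embedded.

If $\tilde M$ is closed, put $N=\tilde M$. Otherwise let $N$ be a long Dehn filling of all the cusps of $\tilde M$. By Thurston's Dehn filling theorem, we may assume that $N$ is hyperbolic and that a neighborhood of the union of the closed $\varepsilon$-balls embeds in $N$ by a $2$-bilipschitz map. In both cases $\pi_1(N)$ is generated by $n$ elements.

For a measurable set $E\subset N$ and a vertex $x$ of $\Gamma_H$, let $f_E(x)$ be the proportion of the volume of $B(x,\varepsilon/8)$ that is mapped into $E$. Then $\mu(E)=m(f_E)$ is a measure on $N$ with bounded density and total mass $[G:H]$. Put
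$$A_E=\{x: f_E(x)\ge1/2\}.$$

We use the relative isoperimetric inequality in balls, in two ways. First, an edge $xy$ of $\delta A_E$ forces $E$ to have a definite amount of perimeter in $B(x,\varepsilon)$. Second, the perimeter of $E$ in $B(x,\varepsilon/8)$ is at least a definite multiple of $\min\{f_E(x),1-f_E(x)\}$. These balls have bounded overlap, and the multiplicities of $S$ are bounded. Hence
$$\ell(A_E)\le C_1\Per(E)/s\quad\text{and}\quad|m(A_E)-\mu(E)|\le C_1\Per(E)/s$$
for a universal constant $C_1$.

Put $L=C_1(4\pi n+10)/s$ and $k=200^2(L+1)^2$. If $[G:H]\le2k$, then \eqref{eq-index} gives the result. Otherwise Proposition \ref{prop-area} provides a set $E$ with $k/2\le\mu(E)\le3k/4$ and $\Per(E)\le4\pi n+10$. Then
$$k/4\le m(A_E)\le k\quad\text{and}\quad\ell(A_E)\le\sqrt k/200.$$
By Proposition \ref{prop-graph}, $\rk(G,H)\le3000\log k\le C\log(2+n/s)$.
\end{proof}

Taking $S=\{o\}$ proves Theorem \ref{thm-main} for orientable hyperbolic manifolds of finite volume.

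\section{Small manifolds}\label{sec-small}

In this section we prove Theorem \ref{thm-small}. We keep the notation of Section \ref{sec-hyp} and assume that $M$ is small of rank $r$. Then every action of $G$ on a tree, without inversions and with elliptic cusp subgroups, has a global fixed point, see \cite[Section 2.3]{CS}.

Put $s=\lfloor r/(2\Delta+14)\rfloor$. If $s=0$, then $r$ is bounded and the theorem follows from Section \ref{sec-hyp}. So we assume that $s\ge1$. By Proposition \ref{prop-hyp}, it suffices to find an admissible multiset of $s$ vertices with multiplicities at most $\Delta$.

Call a connected subset of $M$ or subgraph of $\Gamma$ {\it full} if its fundamental group maps onto $G$.

\begin{lemma}\label{lem-full}
If $F$ is a set of at most $2s$ edges of $\Gamma$, then exactly one component of $\Gamma\setminus F$ is full.
\end{lemma}

\begin{proof}
Let $W$ be the set of endpoints of the edges in $F$. Let $U$ be the union of the balls $B_v$, $v\in W$, and of the thin components that meet them.

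By the choice of $\varepsilon$, a ball $B_v$ meets at most one thin component. Its intersection with that component, or with another ball, is connected, because the relevant lifts to $\mathbb H^3$ are unique and convex. By van Kampen's theorem, each component of $U$ has a group generated by at most $(\Delta+6)|F|<r$ elements. So no component of $U$ is full.

Let $T$ be a thin component other than those used to define $U$. The balls that meet $T$ cover its boundary torus, and none has its center in $W$. Their centers therefore lie in a single component of $\Gamma\setminus F$.

For a component $K$ of $\Gamma\setminus F$, let $P_K$ be the union of the balls $B_v$ with $v\in K\setminus W$ and of the thin components assigned to $K$ in this way. The open sets $P_K$ are pairwise disjoint. Their union $P$ satisfies $M=U\cup P$.

A cover of $M$ by two open sets exhibits $G$ as the fundamental group of a bipartite graph of groups. Its vertex groups are the images in $G$ of the groups of the components of the two sets, and its edge groups come from the components of their intersection. For the cover $U\cup P$ the cusp subgroups are elliptic, so one vertex group equals $G$. Hence some $P_K$ has a full component. Every loop in $P_K$ can be pushed out of the thin components and then homotoped to an edge loop in $K$. Thus $K$ is full.

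Suppose that a second component $K'$ is full. The open sets $U\cup P_K$ and $U\cup(P\setminus P_K)$ cover $M$, intersect in $U$, and contain $K$ and $K'$ respectively. So $G$ fixes two distinct vertices of the associated tree, and hence an edge. This makes a component of $U$ full, which is a contradiction.
\end{proof}

Denote the full component by $K(F)$. If $F\subset F'$ and $|F'|\le2s$, then $K(F')\subset K(F)$. Call a set $E$ of vertices of $\Gamma$ {\it light} if $|\delta E|\le s$ and $E$ is disjoint from $K(\delta E)$. If $|\delta E|\le s$, then exactly one of $E$ and its complement is light. The next lemma is a standard argument from the theory of tangles in graphs \cite{RS}.

\begin{lemma}\label{lem-linked}
There is a multiset $S$ of $s$ vertices such that $|S\cap E|\le|\delta E|$ for every light set $E$.
\end{lemma}

\begin{proof}
Suppose that $S$ satisfies these inequalities, that $|S|<s$, and that no vertex can be added to $S$. Call a light set {\it tight} if equality holds for it. Then every vertex lies in a tight set.

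Let $E_1$ and $E_2$ be tight. Both are disjoint from $K(\delta E_1\cup\delta E_2)$. So $E_1\cap E_2$ is either light or has more than $s$ boundary edges. In both cases $|\delta(E_1\cap E_2)|\ge|S\cap E_1\cap E_2|$. Therefore
$$|\delta(E_1\cup E_2)|\le|\delta E_1|+|\delta E_2|-|\delta(E_1\cap E_2)|\le|S\cap(E_1\cup E_2)|<s.$$
It follows that $E_1\cup E_2$ is light and tight. Hence the set of all vertices is light, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-small}]
Let $S$ be given by Lemma \ref{lem-linked}. If $s\ge\Delta$, then single vertices are light. So the multiplicities of $S$ are at most $\Delta$ in all cases. Condition (A1) is trivial when $|\delta E|>s$. Otherwise it holds because $E$ or its complement is light.

To prove (A2), let $A$ be a set of vertices of $\Gamma_H$ with $m(A)\le[G:H]/2$ and $\ell(A)<1/2$. The image $F$ of $\delta A$ in $\Gamma$ has fewer than $s/2$ edges. The complement of $K(F)$ is light, so more than half of $S$ lies in $K(F)$.

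Since $K(F)$ is full, its preimage in $\Gamma_H$ is connected. This preimage has no edge in $\delta A$, so it is either contained in $A$ or disjoint from $A$. The first case would give $m(A)>[G:H]/2$. Thus the push-forward $u$ of $A$ to $\Gamma$ has median $0$, and \eqref{eq-poincare} gives $m(A)=m(u)\le\ell(A)$.

So $S$ is admissible. Since $s$ is at least a universal multiple of $r$, Proposition \ref{prop-hyp} gives the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-final}

Let $M$ be a compact connected $3$-manifold and $G=\pi_1(M)$. Let $H$ be a subgroup of finite index $d$ with $n$ generators. We use geometrization freely, see \cite{AFW}.

If $G_0$ has index $2$ in $G$, then $H\cap G_0$ is generated by at most $2n$ elements, and
\begin{equation}\label{eq-two}
\rk(G,H)\le\rk(G_0,H\cap G_0)+1.
\end{equation}
So we may assume that $M$ is orientable. We also cap off its boundary spheres.

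There is nothing to prove when $\rk(G)\le4$. This covers finite groups, $\Z$, $\Z/2\Z*\Z/2\Z$, groups of Sol manifolds, and groups of Seifert manifolds whose base orbifold has non-negative Euler characteristic.

We will use the first $\ell^2$-Betti number $b_1^{(2)}$. It is multiplicative under passage to finite index subgroups, and is at most $n-1$ for an infinite group with $n$ generators. Hence an infinite group with $b_1^{(2)}\ge1/c$ has no $n$-generated subgroup of finite index greater than $cn$.

\subsection{The manifold is reducible or has a boundary component of genus at least two}
Apart from the cases just excluded, $b_1^{(2)}(G)\ge1/6$ by \cite{LL}. So $d\le6n$, and \eqref{eq-index} applies.

\subsection{The manifold is hyperbolic or Seifert fibered}
The hyperbolic case was treated in Section \ref{sec-hyp}. In the Seifert case, let $z$ be a regular fiber. Then $G/\langle z\rangle$ is the group of a hyperbolic $2$-orbifold, and its first $\ell^2$-Betti number is at least $1/84$. So $\langle H,z\rangle$ has index at most $84n$, and \eqref{eq-index} applies again.

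\subsection{The JSJ decomposition is non-trivial}
Here $M$ is irreducible, has empty or toral boundary, and is not geometric. The action of $G$ on the JSJ tree is $4$-acylindrical \cite{CeS}. The action of $H$ is $4$-acylindrical and minimal, and $H$ is non-cyclic and freely indecomposable.

We use two theorems of Weidmann on a minimal $k$-acylindrical splitting of such a group with $n$ generators. By \cite{W1} the splitting has at most $1+2k(n-1)$ vertices. By \cite{W2} the sum of the ranks of its vertex groups is at most $(2k+1)n$ plus twice the sum of the ranks of its edge groups.

So the splitting of $H$ has at most $8n$ vertices. Its underlying graph has first Betti number at most $n$, so it has at most $9n$ edges. The edge groups have rank $2$. Hence each vertex group of $H$ has rank at most $45n$.

The preimage of a JSJ piece of $M$ in the cover associated with $H$ has at most $8n$ components. One of them therefore has degree at least $d/(8n)$. In other words, some vertex stabilizer $G_v$ of $G$ satisfies
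$$[G_v:H\cap G_v]\ge d/(8n).$$

The piece is hyperbolic or Seifert fibered, and $H\cap G_v$ has at most $45n$ generators. By the previous cases, we can adjoin at most $C\log(n+2)$ elements to $H$ and obtain a subgroup $H'$ containing $G_v$. Then $[H':H]\ge d/(8n)$, so $H'$ has index at most $8n$ in $G$. A last application of \eqref{eq-index} finishes the proof of Theorem \ref{thm-main}.

\section{Maps of non-zero degree}\label{sec-degree}

\begin{proof}[Proof of Proposition \ref{prop-degree}]
a) The map lifts to the cover of $N$ associated with the image of $\pi_1(M)$. Since the degree is non-zero, this cover is finite. The image is generated by $\rk(M)$ elements, so the first inequality follows from Theorem \ref{thm-main} and \eqref{eq-index}. For the second we may assume that $\rk(M)<\rk(N)$, and then Theorem \ref{thm-small} applies.

b) Let $m_1,\dots,m_w$ be generating meridians of $L$, where $w=w(L)$. Their images in the $\pi$-orbifold group are involutions outside the index $2$ subgroup $\pi_1(M_2(L))$. As in \cite{BJW}, this subgroup is generated by the products $m_1m_i$ with $2\le i\le w$. Now apply a).

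c) This follows from \eqref{eq-two} and Theorem \ref{thm-main}, with $G_0=\pi_1(M_2(L))$.
\end{proof}

\end{document}
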